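\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\sg}{\overline{\sigma}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
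\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fy}{\mathfrak{y}}

\begin{document}

\title{Parabolic restriction of Breuil--M\'ezard cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a finite extension of $\bbQ_p$, and let $\rb$ be a direct sum of mod $p$ representations of its absolute Galois group. We determine the equivariant localization, along the locus of direct sums, of the special fibre of every potentially crystalline deformation ring of $\rb$ with regular Hodge--Tate weights. It follows that Breuil--M\'ezard cycles, whenever they exist, are compatible with derived parabolic restriction. Nothing is assumed about $p$, $F$, the dimension or the genericity of $\rb$. For representations induced from an unramified extension of prime degree $\ell \neq p$, we obtain a congruence modulo $\ell$.
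\end{abstract}

\maketitle

\section{Introduction}

Much of what is expected of the mod $p$ Langlands correspondence for $\GL_n(F)$ is encoded in the \textbf{Breuil--M\'ezard conjecture} \cite{BM}. Let $\rb$ be an $n$-dimensional mod $p$ representation of the Galois group of a $p$-adic field $F$. In the geometric form given by Emerton and Gee \cite{EG14,EG23}, the conjecture attaches to each Serre weight $\sigma$ a cycle $Z_{\rb}(\sigma)$ on the deformation space of $\rb$. It asserts that the special fibre of a potentially crystalline deformation ring $R_{\rb}^{\lambda,\tau}$ decomposes into these cycles in the same way that a certain representation $\sg(\lambda,\tau)$ of $\GL_n(\cO_F)$ decomposes into Serre weights.

In the categorical program of Emerton, Gee and Hellmann \cite{EGH}, the cycle $Z_{\rb}(\sigma)$ comes from the support of a coherent sheaf attached to the compact induction of $\sigma$. As in the conjectures away from $p$ (see \cite{Hel}), one expects this assignment to respect parabolic induction and its adjoints. Heyer \cite[\S 4.3]{Hey} has computed the derived left adjoint of parabolic induction on compact inductions: for a parabolic subgroup $P = MN$, it replaces $\sigma$ by the cohomology $\mathrm{H}^\bullet(N(\cO_F),\sigma)$, up to a twist and a shift. (These cohomology groups are studied further in \cite{BJPS}.) This raises the question of whether the Breuil--M\'ezard cycles for $\GL_n$ and for $M$ are related by the same operation.

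The categorical correspondence has been constructed for $\GL_2(\bbQ_p)$ in \cite{DEG}. In higher rank, the most detailed descriptions of the cycles $Z_{\rb}(\sigma)$ come from local models \cite{LLHLM,FLH}, which require $F$ to be unramified and the parameters to be generic. We answer the question for all $n$, $F$, $p$ and $P$.

\begin{thm*}
Suppose $\rb = \rb_1 \oplus \cdots \oplus \rb_r$, and let $P = MN$ be the corresponding block upper triangular subgroup of $\GL_n$. Let $\loc$ denote equivariant localization of cycles along the locus of direct sums, as defined in Section \ref{sec:cycles}.
\begin{enumerate}
\item For every regular Hodge type $\lambda$ and every inertial type $\tau$, we have
$$\loc Z\big(R_{\rb}^{\lambda,\tau}/\varpi\big) = \sum \sgn(w)\, Z\big(R_{\rb_1}^{\lambda_1,\tau_1}/\varpi\big) \boxtimes \cdots \boxtimes Z\big(R_{\rb_r}^{\lambda_r,\tau_r}/\varpi\big).$$
The sum runs over all ways $w$ of distributing the Hodge--Tate weights among the summands, and all decompositions $\tau \cong \bigoplus_i \tau_i$.
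\item If the Breuil--M\'ezard conjecture holds for $\rb$ and the $\rb_i$, then for every Serre weight $\sigma$ we have
$$\loc Z_{\rb}(\sigma) = \sum_j (-1)^j \big(Z_{\rb_1} \boxtimes \cdots \boxtimes Z_{\rb_r}\big)\big(\theta \otimes \mathrm{H}^j(N(\cO_F),\sigma)\big),$$
where $\theta$ is the explicit character of Lemma \ref{lem:euler}.
\end{enumerate}
If instead $\rb$ is induced from an unramified extension of prime degree $\ell \neq p$, then the analogous identities hold modulo $\ell$ (Theorem \ref{thm:main} and Corollary \ref{cor:BM}).
\end{thm*}

A few words about this statement are in order. Part (1) is unconditional, and the $\rb_i$ need not be irreducible or distinct. The hypothesis of part (2) is what gives meaning to the cycles appearing there; we do not prove the Breuil--M\'ezard conjecture. Part (2) produces Serre weights of $\rb$ from those of the $\rb_i$, but the resulting criterion is only sufficient (see \S\ref{sec:example}). We do not know of an earlier result of this form.

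The proof needs no description of the special fibres. Instead, we attach to a cycle an equivariant multiplicity in the sense of Rossmann and Brion \cite{Ros,Bri}. This is an Euler characteristic, so it can be computed on the generic fibre, which is smooth. There the Bloch--Kato dimension formula shows that each component of the fixed locus contributes a sign times a universal constant. The signs turn out to be those of the Weyl character formula.

Several of these ideas have precedents. Equivariant localization was applied to Breuil--M\'ezard cycles by Feng and Le Hung \cite{FLH}, using a torus action on local models. The fact that a Lagrangian contributes only a sign is familiar from the work of Maulik and Okounkov \cite{MO}. The congruence modulo $\ell$ is a form of Smith theory, in the spirit of \cite{TV}. It would be interesting to extend the method to other dual groups, and to twisted endoscopy.

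\section{Preparation}

\subsection{}
Let $F/\bbQ_p$ be an extension of degree $d$, with ring of integers $\cO_F$, residue field $k$, absolute Galois group $G_F$ and inertia group $I_F$. Our coefficient field is a sufficiently large finite extension $E/\bbQ_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\bbF$. We set $\Sigma := \Hom(F,E)$. The absolutely irreducible constituents of all inertial types we consider are assumed to be defined over $E$. The cyclotomic character has Hodge--Tate weight $1$, and corresponds under local class field theory to the norm on $\cO_F^\times$.

Fix a continuous representation $\rb: G_F \to \GL_n(\bbF)$, with universal lifting ring $R_{\rb}^\square$. Let $\lambda = (\lambda_\kappa)_{\kappa \in \Sigma}$ be a tuple of dominant weights of $\GL_n$, and let $\tau$ be an inertial type. We write $R_{\rb}^{\lambda,\tau}$ for the reduced, $\cO$-flat quotient of $R_{\rb}^\square$ which parametrizes potentially crystalline lifts of type $\tau$ with $\kappa$-Hodge--Tate weights
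$$h_{\kappa,a} := \lambda_{\kappa,a} + n - a, \qquad 1 \leq a \leq n.$$
By \cite[Cor. 2.7.7, Thm. 3.3.8]{Kis08}, this description of its points is valid over all finite $E$-algebras, and its generic fibre is either empty or regular of pure dimension
$$D := n^2 + d\,n(n-1)/2.$$
We write $Z(R_{\rb}^{\lambda,\tau}/\varpi)$ for the $D$-dimensional cycle of the special fibre.

\subsection{}\label{sec:BM}
Let $(T,\psi)$ consist of a maximal torus of $\GL_{n/k}$ and a character of $T(k) \cong \prod_j k_j^\times$. The Frobenius conjugates of the components of $\psi$ form a tame inertial type $\tau(T,\psi)$. This identifies tame types with geometric conjugacy classes of pairs. For tame $\tau$, set
$$\chi_\tau := \sum_{\tau(T,\psi) \cong \tau} \frac{R_T(\psi)}{\langle R_T(\psi),R_T(\psi)\rangle}, \qquad \varepsilon(\tau) := (-1)^{n - f(\tau)}.$$
Here the sum is over $\GL_n(k)$-conjugacy classes of pairs, $R_T(\psi)$ is the Deligne--Lusztig character, and $f(\tau)$ is the number of Frobenius orbits of characters in $\tau$, counted with multiplicity. By \cite[Thm. 10.7]{DL}, $\varepsilon(\tau)\chi_\tau$ is the character of an irreducible representation $\sigma(\tau)$. This is the potentially crystalline type attached to $\tau$; for example, it is trivial when $\tau$ is.

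For a compact $p$-adic group $K$, let $K_0(K)$ be the Grothendieck ring of finite-dimensional smooth $\bbF$-representations. Let $V_{\lambda_\kappa}$ be the algebraic representation of highest weight $\lambda_\kappa$, on which $\GL_n(\cO_F)$ acts through $\kappa$. We let $\sg(\lambda,\tau) \in K_0(\GL_n(\cO_F))$ denote the reduction of $\sigma(\tau) \otimes \bigotimes_\kappa V_{\lambda_\kappa}$.

We say that \emph{the Breuil--M\'ezard conjecture holds for $\rb$} if there is a homomorphism $Z_{\rb}$ from $K_0(\GL_n(\cO_F))$ to cycles such that
$$Z_{\rb}(\sg(\lambda,\tau)) = Z(R_{\rb}^{\lambda,\tau}/\varpi) \qquad \textnormal{for all $\lambda$ and all tame $\tau$.}$$
Up to normalizations, this is part of \cite[Conj. 4.2.1]{EG14}, which also covers wild types and predicts that $Z_{\rb}(\sigma)$ is effective for irreducible $\sigma$.

\subsection{}\label{sec:cases}
We treat two cases at once. In both, the space of $\rb$ is a sum $\bigoplus_{i=1}^r V_i$ of consecutive coordinate blocks of sizes $n_i$, and $\nu(a) \in \{1,\ldots,r\}$ denotes the block containing the $a$th basis vector. In both, we have a group $A$ and a homomorphism $\deg: G_F \to A$ such that $\rb(g)V_i = V_{i + \deg g}$.

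\begin{enumerate}
\item[(I)] $\rb = \bigoplus_i \rb_i$. We set $A := \bbZ$, $\deg := 0$, $C := \bbQ$ and $H := \prod_i \GL_{n_i}(\cO_F)$.
\item[(II)] $\rb = \Ind_{G_{F'}}^{G_F} \rb'$, where $F'/F$ is unramified of prime degree $\ell \neq p$ and $\rb'$ has dimension $m$. Choose a Frobenius element $\Fr \in G_F$. We take $V_1 = \rb'$ and $V_i = \Fr^{i-1}V_1$, so that $r = \ell$ and $n_i = m$. We set $A := \bbZ/\ell$, let $\deg$ be the unramified homomorphism with $\deg \Fr = 1$, and set $C := \bbF_\ell$ and $H := \GL_m(\cO_{F'}) \subset \GL_n(\cO_F)$.
\end{enumerate}

Let $P = MN \subset \GL_n$ be the block upper triangular subgroup, and define
$$D^\circ := \sum_i \big(n_i^2 + d\,n_i(n_i-1)/2\big), \qquad \delta := D - D^\circ = (d+2)\dim N,$$
$$c := (-1)^{\dim N} \prod_{\nu(a) < \nu(b)} (\nu(a) - \nu(b))^{d+2} \in C^\times.$$
In case (II), we fix an extension $\tilde\kappa$ of each $\kappa \in \Sigma$ to $F'$. We number the extensions of $\kappa$ as $\kappa_1,\ldots,\kappa_\ell$, in such a way that the $\tilde\kappa$-Hodge--Tate weights of $\Fr^{i-1}V$ are the $\kappa_i$-Hodge--Tate weights of $V$, for all de Rham representations $V$ of $G_{F'}$.

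\subsection{}\label{sec:coords}
Call a lift $\rho$ of $\rb$ \emph{graded} if $\rho(g)V_i = V_{i+\deg g}$ for all $g$ and $i$. Choose topological generators $g_1,\ldots,g_s$ of $G_F$, and lifts $\tilde g_l \in \GL_n(\cO)$ of the $\rb(g_l)$ having the same block shape. Writing $\rho(g_l) = \tilde g_l + X^{(l)}$ presents $R_{\rb}^\square$ as a quotient of
$$S := \cO[\![X^{(l)}_{ab}]\!].$$
We give $X_{ab}^{(l)}$ the weight $\nu(a) - \nu(b) - \deg g_l \in A$. Let $y_1,\ldots,y_e$ be the variables of nonzero weight, and let $w_1,\ldots,w_e$ be their weights. Set
$$\fy := (y_1,\ldots,y_e), \qquad S^\circ := S/\fy, \qquad \Sb := S/\varpi.$$

The ring $R_{\rb}^\square/\fy$ parametrizes graded lifts. In case (I) it is $\widehat{\bigotimes}_i R_{\rb_i}^\square$. In case (II) it is a power series ring in $(\ell-1)m^2$ variables over $R_{\rb'}^\square$, the variables recording the matrices of $\Fr: V_i \to V_{i+1}$ for $i < \ell$.

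\subsection{}\label{sec:splittings}
A \emph{splitting} of $(\lambda,\tau)$ is a pair $(w,\tau')$ of the following kind.
\begin{itemize}
\item The datum $w$ distributes, for each $\kappa$, the integers $h_{\kappa,a}$ into blocks of sizes $n_1,\ldots,n_r$.
\item In case (I), $\tau'$ is a tuple of inertial types $\tau_i$ of dimension $n_i$ with $\bigoplus_i \tau_i \cong \tau$. In case (II), it is an inertial type for $F'$ such that the sum of its conjugates by $1,\Fr,\ldots,\Fr^{\ell-1}$ is $\tau$.
\end{itemize}
We set $\sgn(w) := (-1)^u$, where $u$ counts the triples $(\kappa,h,h')$ in which $h < h'$ and $h$ lies in an earlier block than $h'$.

The $i$th block of $w$ at $\kappa$ prescribes Hodge--Tate weights for $\rb_i$ at $\kappa$ in case (I), and for $\rb'$ at $\kappa_i$ in case (II). Let $\lambda'$ be the resulting Hodge type. We obtain a quotient $R_H^{\lambda',\tau'}$ of $R_{\rb}^\square/\fy$. It is $\widehat{\bigotimes}_i R_{\rb_i}^{\lambda_i,\tau_i}$ in case (I), and a power series ring over $R_{\rb'}^{\lambda',\tau'}$ in case (II). This ring is $\cO$-flat, and its generic fibre is empty or regular of pure dimension $D^\circ$. For tame $\tau'$ we also obtain a class $\sg(\lambda',\tau') \in K_0(H)$, as in \S\ref{sec:BM}.

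\section{Graded modules vs.\ cycles}\label{sec:cycles}

In this section we construct the map $\loc$. Since $S$ is a power series ring with weights of both signs, we give the details.

\subsection{}
We have $S = \prod_{\alpha \in A} S_\alpha$. A \emph{graded module} is a finitely generated $S$-module $L$ with a topological decomposition $L = \prod_\alpha L_\alpha$ satisfying $S_\alpha L_\beta \subset L_{\alpha+\beta}$. Such a module is generated by finitely many homogeneous elements, by Nakayama's lemma. Annihilators are homogeneous, and kernels and cokernels of graded maps are graded. In case (II), a grading is the same as an action of $\mu_\ell \subset \cO^\times$.

Call an ideal of $\Sb$ \emph{elementary} if it is a homogeneous prime ideal (case (I)), or the intersection of a $\mu_\ell$-orbit of prime ideals (case (II)). A homogeneous element which does not lie in an elementary ideal $\fq$ is a nonzerodivisor on $\Sb/\fq$.

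\begin{lemma}\label{lem:devissage}
Every graded $\Sb$-module $L$ has a finite graded filtration whose subquotients are shifts of modules $\Sb/\fq$ with $\fq$ elementary.
\end{lemma}

\begin{proof}
Suppose $L \neq 0$. Let $\fr$ be a minimal prime over the annihilator $\mathfrak{a}$ of $L$, and let $\fq$ be generated by the homogeneous elements of $\fr$. In case (II), $\fq$ is the intersection of the orbit of $\fr$.

In case (I), we claim that $\fq = \fr$. Consider the automorphism of $\Sb[\![v]\!]$ which fixes $v$ and multiplies $\Sb_\alpha$ by $(1+v)^\alpha$. It preserves $\mathfrak{a}[\![v]\!]$, and so permutes the minimal primes over this ideal. It is the identity modulo $v$, so it preserves $\fr[\![v]\!]$. Hence, if $f = \sum_\alpha f_\alpha \in \fr$, then $\sum_\alpha \binom{\alpha}{j} f_\alpha \in \fr$ for all $j \geq 0$. The functions $\alpha \mapsto \binom{\alpha}{j}$ with $j < p^u$ span the $\bbF_p$-valued functions on $\bbZ/p^u$. Therefore
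$$\sum_{\alpha \equiv \beta \bmod p^u} f_\alpha \in \fr \qquad \textnormal{for all $\beta$ and $u$.}$$
These elements converge to $f_\beta$ as $u \to \infty$, and $\fr$ is closed. This proves the claim.

In both cases the submodule $L[\fq]$ killed by $\fq$ is graded, and its localization at $\fr$ is nonzero. Choose a homogeneous element of $L[\fq]$ with nonzero image in $L_\fr$. Its annihilator is homogeneous and lies between $\fq$ and $\fr$, so it equals $\fq$. We conclude by noetherian induction.
\end{proof}

\subsection{}
Let $\Lambda$ be the localization at $(1-t)$ of $\bbZ[t^{\pm1}]$ in case (I), and of $\bbZ[t]/(1 + t + \cdots + t^{\ell-1})$ in case (II). This is a discrete valuation ring with uniformizer $1-t$ and residue field $C$. For nonzero $\alpha \in A$, the element $(1-t^\alpha)/(1-t)$ is a unit with residue $\alpha$.

Let $L$ be a graded module. The Koszul homology $\mathrm{H}_i(y;L)$ with respect to $y_1,\ldots,y_e$ is graded and finitely generated over $S^\circ$, so it has only finitely many weights. Let $\fp$ be a prime of $S^\circ$, with preimage $\fP \subset S$, and suppose $(L/\fy L)_\fp$ has finite length. We define
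$$h_\fp(L) := \frac{\sum_{i,\alpha} (-1)^i \len\big((\mathrm{H}_i(y;L)_\alpha)_\fp\big)\, t^\alpha}{\prod_j (1 - t^{w_j})} \in \operatorname{Frac}\Lambda.$$
The finiteness condition depends only on the support of $L$, so it passes to subquotients. We have the following properties.
\begin{enumerate}
\item[(a)] $h_\fp$ is additive on short exact sequences, and shifting the grading multiplies it by a power of $t$. It vanishes if $L_\fP = 0$.
\item[(b)] If $L$ is a quotient of $S^\circ$, then $h_\fp(L) = \len L_\fp$.
\item[(c)] If $y_j$ is injective on $L_\fP$, then $(1 - t^{w_j})h_\fp(L) = h_\fp(L/y_jL)$.
\end{enumerate}
Indeed, (a) follows from the long exact sequence, and in (b) the Koszul differentials vanish. For (c), apply (a) to the kernel and cokernel of multiplication by $y_j$.

\begin{lemma}\label{lem:pole}
If $L$ is a graded $\Sb$-module with $L_\fP \neq 0$, then $h_\fp(L)$ has valuation at least $-\dim L_\fP$.
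\end{lemma}

\begin{proof}
We use induction on $\dim L_\fP$. By Lemma \ref{lem:devissage} and (a), we may assume $L = \Sb/\fq$ with $\fq$ elementary. If $\fy L = 0$, then $h_\fp(L)$ is an integer by (b). Otherwise some $y_j$ is a nonzerodivisor on $L$. Then $(L/y_jL)_\fP$ has smaller dimension, and (c) gives the result.
\end{proof}

\subsection{}
Let $\cZ$ be the group of cycles on $\operatorname{Spec}\Sb$ generated by the $Z(\Sb/\fq)$, where $\fq$ is elementary, $\dim \Sb/\fq = D$, and $\dim \Sb/(\fq + \fy) \leq D^\circ$. These generators are linearly independent. Suppose $L$ is a graded $\Sb$-module satisfying
\begin{equation}\label{eq:dims}
\dim L \leq D, \qquad \dim L/\fy L \leq D^\circ.
\end{equation}
For a prime $\fp$ of $S^\circ/\varpi$ of dimension $D^\circ$, we have $\dim L_\fP \leq \delta$, with strict inequality if $\dim L < D$. By Lemma \ref{lem:pole}, we may therefore define
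$$e_\fp(L) := \big((1-t)^\delta h_\fp(L) \bmod (1-t)\big) \in C.$$
This is additive, is unchanged by shifts, and vanishes if $\dim L < D$. By Lemma \ref{lem:devissage}, the $D$-dimensional cycle $Z(L)$ lies in $\cZ$, and there is a unique homomorphism $\loc$ on $\cZ$ such that
\begin{equation}\label{eq:loc}
\loc Z(L) = c \sum_\fp e_\fp(L)\,[\fp]
\end{equation}
for all such $L$. It takes values in $D^\circ$-dimensional cycles on $\operatorname{Spec} S^\circ/\varpi$ with coefficients in $C$.

The next lemma lets us compute in characteristic zero.

\begin{lemma}\label{lem:special}
Let $R$ be a graded, $\cO$-flat quotient of $S$ with $\dim R/(\varpi,\fy) \leq D^\circ$. For every prime $\fp$ of $S^\circ/\varpi$ of dimension $D^\circ$, we have
$$h_\fp(R/\varpi) = \sum_{\fq} \len\big(S^\circ_\fp/(\fq,\varpi)\big)\, h_\fq(R),$$
where $\fq$ runs over the minimal primes of $R/\fy$ which are contained in $\fp$ and do not contain $\varpi$.
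\end{lemma}

\begin{proof}
Flatness gives graded exact sequences
$$0 \longrightarrow \mathrm{H}_i(y;R)/\varpi \longrightarrow \mathrm{H}_i(y;R/\varpi) \longrightarrow \mathrm{H}_{i-1}(y;R)[\varpi] \longrightarrow 0.$$
Each $Q := (\mathrm{H}_i(y;R)_\alpha)_\fp$ is a finitely generated module over $(R/\fy)_\fp$. This ring is artinian modulo $\varpi$, so it has dimension at most $1$. By \cite[Lem. A.2.7]{Ful},
$$\len(Q/\varpi) - \len(Q[\varpi]) = \sum_\fq \len\big(S^\circ_\fp/(\fq,\varpi)\big) \len(Q_\fq).$$
Multiply by $(-1)^it^\alpha$ and sum over $i$ and $\alpha$.
\end{proof}

\section{Some character calculations}

We now work out the representation-theoretic side.

\subsection{Restriction to $H$}
Let $\Delta$ be the virtual algebraic representation of $M$ whose character at $\operatorname{diag}(z_1,\ldots,z_n)$ is
$$\prod_{\nu(a) < \nu(b)} (z_a - z_b).$$
For $\kappa \in \Sigma$, define $\iota_\kappa: H \to M(E)$ by $x \mapsto \kappa(x)$ in case (I), and by $x \mapsto \operatorname{diag}(\kappa_1(x),\ldots,\kappa_\ell(x))$ in case (II). In both cases $\iota_\kappa(x)$ is conjugate to $\kappa(x)$ in $\GL_n(E)$. Let $\overline\Delta \in K_0(H)$ be the reduction of $\prod_\kappa \iota_\kappa^*\Delta$, and define
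$$J: K_0(\GL_n(\cO_F)) \longrightarrow K_0(H), \qquad J(\sigma) := \sigma|_H \cdot \overline\Delta.$$

\begin{lemma}\label{lem:euler}
In case (I), let $\theta$ be the reduction of the character $(x_i)_i \mapsto \prod_i \mathrm{N}_{F/\bbQ_p}(\det x_i)^{n_{i+1} + \cdots + n_r}$ of $H$. Then
$$J(\sigma) = \theta \cdot \sum_j (-1)^j \big[\mathrm{H}^j(N(\cO_F),\sigma)\big].$$
\end{lemma}

\begin{proof}
The group $N(\cO_F)$ is a normal pro-$p$ subgroup of $P(\cO_F)$. Hence $\sigma$ has a $P(\cO_F)$-stable filtration on whose subquotients $N(\cO_F)$ acts trivially. It therefore suffices to treat $\sigma = \bbF$.

Filter $N(\cO_F)$ by distance from the block diagonal. This is a central filtration whose subquotients $U$ are free $\bbZ_p$-modules, and $\mathrm{H}^j(U,\bbF) = \bigwedge^j \Hom(U,\bbF)$. The module $\Hom(U,\bbF)$ is the reduction of a lattice in $\bigoplus_\kappa (U \otimes_{\cO_F,\kappa} E)^*$. By the Hochschild--Serre spectral sequence, the Euler characteristic is the product of those of the subquotients. It is thus the reduction of the virtual representation with character
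$$\prod_\kappa \prod_{\nu(a) < \nu(b)} \big(1 - \kappa(z_b/z_a)\big).$$
Multiplying by $\theta$ gives $\overline\Delta$.
\end{proof}

\subsection{Types}

\begin{lemma}\label{lem:types}
Suppose $\tau$ is tame, and let $x \in H$ have finite order prime to $p$. If the Brauer character of $\overline\Delta$ is nonzero at $x$, then
$$\chi_\tau(x) = \sum_{\tau'} \chi_{\tau'}(x),$$
where $\tau'$ runs over the data of \S\ref{sec:splittings}. Moreover, $\varepsilon(\tau) = \varepsilon(\tau')$, except possibly in case (II) with $\ell = 2$.
\end{lemma}

\begin{proof}
The reduction of $H$ is the group of $k$-points of a subgroup $\mathbf{H} \subset \GL_{n/k}$ which becomes a Levi subgroup over $\overline{k}$. Let ${}^*R$ denote Lusztig restriction to $\mathbf{H}$. By the orthogonality relations, $\langle \chi_\tau, R_T(\psi)\rangle$ is $1$ if $\tau(T,\psi) \cong \tau$, and is $0$ otherwise. The same holds for $\mathbf{H}$. For $T \subset \mathbf{H}$, adjunction and transitivity of Lusztig induction then give
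$$\langle {}^*R\chi_\tau, R_T^{\mathbf{H}}(\psi)\rangle = \langle \chi_\tau, R_T(\psi)\rangle = \Big\langle \sum_{\tau'}\chi_{\tau'}, R_T^{\mathbf{H}}(\psi)\Big\rangle.$$
The group $\mathbf{H}(k)$ is a product of general linear groups, so the $R_T^{\mathbf{H}}(\psi)$ span its class functions. Hence ${}^*R\chi_\tau = \sum_{\tau'}\chi_{\tau'}$.

The hypothesis on $x$ says that different blocks have no eigenvalue in common, so the centralizer of the reduction of $x$ lies in $\mathbf{H}$. The character formula \cite[Prop. 12.2]{DM} then gives $({}^*R\chi_\tau)(x) = \chi_\tau(x)$.

In case (I), the equality of signs holds because $f$ is additive. In case (II), each $\Fr^\ell$-orbit in $\tau'$ gives rise to either one or $\ell$ Frobenius orbits in $\tau$. For odd $\ell$ we thus have $f(\tau) \equiv f(\tau')$ and $n \equiv m$ modulo $2$.
\end{proof}

\begin{lemma}\label{lem:J}
For tame $\tau$, we have in $K_0(H) \otimes C$
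$$J(\sg(\lambda,\tau)) = \sum_{(w,\tau')} \sgn(w)\, \sg(\lambda',\tau').$$
\end{lemma}

\begin{proof}
The character of $V_{\lambda_\kappa}$ is $\det(z_a^{h_{\kappa,b}})/\prod_{a<b}(z_a - z_b)$. Multiplying by $\Delta$ leaves only the Weyl denominator of $M$. Expanding the determinant along the blocks of rows, and taking the product over $\kappa$, we obtain
$$J(\sg(\lambda,\mathbf{1})) = \sum_w \sgn(w)\, \sg(\lambda',\mathbf{1}).$$
By Lemma \ref{lem:types}, the classes $\sg(0,\tau)|_H \cdot \overline\Delta$ and $\sum_{\tau'} \varepsilon(\tau)\varepsilon(\tau')\, \sg(0,\tau') \cdot \overline\Delta$ have the same Brauer character, so they are equal. Multiplying both by $\sg(\lambda,\mathbf{1})|_H$ gives
$$J(\sg(\lambda,\tau)) = \sum_{(w,\tau')} \sgn(w)\,\varepsilon(\tau)\varepsilon(\tau')\, \sg(\lambda',\tau')$$
in $K_0(H)$. Finally, $\varepsilon(\tau)\varepsilon(\tau') = 1$ in $C$.
\end{proof}

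\section{Localization calculations}

Fix $\lambda$ and $\tau$, with $\tau$ not necessarily tame, and set $R := R_{\rb}^{\lambda,\tau}$.

\subsection{The special fibre}
We first check that $R/\varpi$ is graded and satisfies \eqref{eq:dims}.

\begin{lemma}\label{lem:graded}
The kernel of $S \to R$ is homogeneous.
\end{lemma}

\begin{proof}
Since $R$ is reduced and $\cO$-flat, this kernel consists of the elements vanishing at all lifts $\rho$ of type $(\lambda,\tau)$ over finite extensions of $\cO$. Let $u$ be any unit in $\overline{\bbZ}_p$ in case (I), or any element of $\mu_\ell$ in case (II). Set $u^\nu := \operatorname{diag}(u^{\nu(a)})$ and
$$\rho^u(g) := u^{-\deg g}\, u^\nu \rho(g) u^{-\nu}.$$
This is again a lift of $\rb$. It is conjugate to an unramified twist of $\rho$, so it has type $(\lambda,\tau)$. Passing from $\rho$ to $\rho^u$ multiplies a coordinate of weight $\alpha$ by $u^\alpha$.

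If $f = \sum_\alpha f_\alpha$ lies in the kernel, then $\sum_\alpha u^\alpha f_\alpha(\rho) = 0$ for all $u$. In case (I), this is a Laurent series in $u$ which converges and vanishes on the unit circle. In case (II), it is a finite Fourier sum. In either case every $f_\alpha(\rho)$ vanishes.
\end{proof}

A graded point of the special fibre need not have a graded lift, so the next bound requires an argument. We use the Emerton--Gee stack $\cX_n$ of \'etale $(\varphi,\Gamma)$-modules of rank $n$, and the following facts from \cite{EG23}.
\begin{itemize}
\item The stack $\cX_{n,\red}$ is algebraic, of finite type, and of pure dimension $d\,n(n-1)/2$ (Thm. 6.5.1). The ring $R_{\rb}^\square$ is versal for $\cX_n$ (Prop. 3.6.3), and its quotient $R_{\rb}^{\mathrm{alg}}$ cut out by $\cX_{n,\red}$ has dimension $D$ (compare the proof of Thm. 4.8.14).
\item The morphism $\operatorname{Spf} R/\varpi \to \cX_n$ factors through a closed substack $\overline{\cX}^{\lambda,\tau}$ which is algebraic and of finite type over $\bbF$ (Prop. 4.8.10, Thm. 4.8.12).
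\item Over a finite type $\bbF$-algebra, the Herr complex of a $(\varphi,\Gamma)$-module is perfect in degrees $[0,2]$ and commutes with base change (Thm. 5.1.22).
\end{itemize}

\begin{lemma}\label{lem:dim}
We have $\dim R/(\varpi,\fy) \leq D^\circ$.
\end{lemma}

\begin{proof}
Let $B$ be the reduced quotient of $R/(\varpi,\fy)$. Suppose first that we are in case (I). Using the direct sum morphism, form the stack
$$\cY := \Big(\prod_i \cX_{n_i}\Big) \times_{\cX_n} \overline{\cX}^{\lambda,\tau}.$$
Its fibre over a $(\varphi,\Gamma)$-module classifies direct sum decompositions with ranks $n_i$. Endomorphisms are given by $\mathrm{H}^0$ of a Herr complex, so they form an affine scheme of finite type over the base. Being a complete system of orthogonal idempotents is a closed condition, and the condition on ranks is open and closed. Therefore $\cY$ is an algebraic stack of finite type over $\bbF$.

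Consequently the ideal of $\cY_\red$ in $\cY$ is nilpotent, and $\cY_\red$ maps into each $\cX_{n_i,\red}$. The universal graded lift gives a morphism $\operatorname{Spf} R/(\varpi,\fy) \to \cY$. It follows that
\begin{equation}\label{eq:alg}
R_{\rb_i}^\square \longrightarrow B \quad \textnormal{factors through} \quad R_{\rb_i}^{\mathrm{alg}}.
\end{equation}
Thus $B$ is a quotient of $\widehat{\bigotimes}_i R_{\rb_i}^{\mathrm{alg}}$, which has dimension $D^\circ$.

In case (II), restriction to $G_{F'}$ gives a map to $R$ from a potentially crystalline lifting ring of $\rb|_{G_{F'}} = \bigoplus_i V_i$. Graded lifts restrict to direct sums. Applying \eqref{eq:alg} over $F'$ to the summand $V_1$, we see that $B$ is a quotient of a power series ring in $(\ell-1)m^2$ variables over $R_{\rb'}^{\mathrm{alg}}$. This again has dimension $D^\circ$.
\end{proof}

\subsection{The generic fibre}
A graded lift in characteristic zero has type $(\lambda,\tau)$ if and only if it is a point of $R_H^{\lambda',\tau'}$ for some splitting $(w,\tau')$, which is then unique. The generic fibres in question are Jacobson. Hence the minimal primes of $R/\fy$ not containing $\varpi$ are exactly the minimal primes of the various $R_H^{\lambda',\tau'}$.

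\begin{lemma}\label{lem:generic}
Let $\fq$ be a minimal prime of $R_H^{\lambda',\tau'}$, for a splitting $(w,\tau')$. Then $(1-t)^\delta h_\fq(R)$ lies in $\Lambda$, and its residue is $\sgn(w)/c$.
\end{lemma}

\begin{proof}
Choose a closed point of $\operatorname{Spec}(S^\circ/\fq)[1/p]$. It corresponds to a graded lift $\rho$ over a finite extension of $E$, and we take dimensions over that field. The local ring $R_\rho$ of $R[1/p]$ at this point is regular.

\vspace{8pt}
\noindent\textit{Step 1. We compute the tangent space of $R_\rho$.}

Write a first-order deformation as $(1 + \epsilon\,\xi(g))\rho(g)$. It is potentially crystalline exactly when the cocycle $\xi$ has class in $\mathrm{H}^1_f(G_F,\ad\rho)$. We denote the space of such cocycles by $\mathrm{Z}^1_f(\ad\rho)$. Since $\rho$ is graded, we have a $G_F$-stable decomposition
$$\ad\rho = \bigoplus_{\alpha \in A} \ad_\alpha, \qquad \ad_\alpha := \bigoplus_{i - j = \alpha} \Hom(V_j,V_i).$$
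For a de Rham representation $V$, \cite[Cor. 3.8.4]{BK} gives $\dim \mathrm{H}^1_f(V) = \dim \mathrm{H}^0(V) + \dim D_{\mathrm{dR}}(V)/\mathrm{Fil}^0$. The last term is the number of positive Hodge--Tate weights. Adding the coboundaries, we get
\begin{equation}\label{eq:tangent}
\begin{split}
\dim \mathrm{Z}^1_f(\ad_\alpha) = {} & \#\{(a,b) : \nu(a) - \nu(b) = \alpha\} \\
& + \#\{(\kappa,h,h') : h > h',\ \mathrm{bl}(h) - \mathrm{bl}(h') = \alpha\}.
\end{split}
\end{equation}
Here $h$ and $h'$ run over the $h_{\kappa,a}$, and $\mathrm{bl}$ denotes the block assigned by $w$. (In case (II), we compute Hodge--Tate weights after restricting to $G_{F'}$.) In particular, $\dim \mathrm{Z}^1_f(\ad_0) = D^\circ$.

\vspace{8pt}
\noindent\textit{Step 2. The ideal $\fy R_\rho$ is generated by a regular sequence of $\delta$ of the $y_j$.}

The differentials of the $X^{(l)}_{ab}$ span the cotangent space of $R_\rho$. The differential of $X^{(l)}_{ab}$ sends $\xi$ to the $(a,b)$ entry of $\xi(g_l)\rho(g_l)$. It therefore vanishes on $\mathrm{Z}^1_f(\ad_\alpha)$ unless $\alpha$ is the weight of $X^{(l)}_{ab}$. We may thus choose a set $Y$ of indices such that the $dy_j$ with $j \in Y$ form a basis of the dual of $\bigoplus_{\alpha \neq 0} \mathrm{Z}^1_f(\ad_\alpha)$. For each $\alpha \neq 0$, the number of $j \in Y$ with $w_j = \alpha$ is given by \eqref{eq:tangent}, and $\#Y = \delta$.

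These $y_j$ are part of a regular system of parameters. Hence $R_\rho/(y_j : j \in Y)$ is a regular local ring of dimension $D^\circ$. It surjects onto $R_\rho/\fy$, which has dimension at least $D^\circ$ because the component defined by $\fq$ passes through $\rho$. A domain has no proper quotient of the same finite dimension, so this surjection is an isomorphism. In particular, $(R/\fy)_\fq$ is a field.

\vspace{8pt}
\noindent\textit{Step 3. We compute the residue.}

By Step 2 and properties (a)--(c) of Section \ref{sec:cycles}, we have
$$h_\fq(R) = \prod_{j \in Y} (1 - t^{w_j})^{-1}.$$
The required residue is therefore $\prod_{j \in Y} w_j^{-1}$. Set $\Pi := \prod_{\nu(a) < \nu(b)} (\nu(a) - \nu(b))$. The first term of \eqref{eq:tangent} contributes $(-1)^{\dim N}\Pi^2$ to $\prod_{j \in Y} w_j$.

In the second term, for each $\kappa$, every unordered pair of weights lying in blocks $i < j$ occurs exactly once. It contributes $i - j$ if the larger weight lies in block $i$, and $j - i$ otherwise. So the second term contributes $\sgn(w)\Pi^d$. Altogether, $\prod_{j \in Y} w_j = \sgn(w)\,c$.
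\end{proof}

\begin{thm}\label{thm:main}
For all $\lambda$ and $\tau$, the cycle $Z(R_{\rb}^{\lambda,\tau}/\varpi)$ lies in $\cZ$, and we have the following equality of cycles with coefficients in $C$:
$$\boxed{\loc Z\big(R_{\rb}^{\lambda,\tau}/\varpi\big) = \sum_{(w,\tau')} \sgn(w)\, Z\big(R_H^{\lambda',\tau'}/\varpi\big).}$$
\end{thm}

\begin{proof}
The first claim follows from Lemmas \ref{lem:graded} and \ref{lem:dim}. By \eqref{eq:loc} and Lemmas \ref{lem:special} and \ref{lem:generic}, the coefficient of $[\fp]$ on the left is
$$\sum_{(w,\tau')} \sgn(w) \sum_\fq \len\big(S^\circ_\fp/(\fq,\varpi)\big),$$
where $\fq$ runs over the minimal primes of $R_H^{\lambda',\tau'}$ contained in $\fp$. That ring is reduced and $\cO$-flat. By \cite[Lem. A.2.7]{Ful}, the inner sum is therefore the length of $(R_H^{\lambda',\tau'}/\varpi)_\fp$.
\end{proof}

In case (I), the cycle of a completed tensor product is the external product of the cycles of its factors \cite[\S 2.2]{EG14}. This gives part (1) of the theorem in the introduction.

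\subsection{Serre weights}
Suppose now that the Breuil--M\'ezard conjecture holds for each $\rb_i$ in case (I), or for $\rb'$ in case (II). Taking the external product of the $Z_{\rb_i}$, or the pullback of $Z_{\rb'}$, gives a homomorphism $Z_H$ on $K_0(H)$. It satisfies $Z_H(\sg(\lambda',\tau')) = Z(R_H^{\lambda',\tau'}/\varpi)$ for all $\lambda'$ and all tame $\tau'$.

\begin{cor}\label{cor:BM}
For all $\lambda$ and all tame $\tau$, we have
\begin{equation}\label{eq:BMloc}
\loc Z\big(R_{\rb}^{\lambda,\tau}/\varpi\big) = Z_H\big(J(\sg(\lambda,\tau))\big).
\end{equation}
If the Breuil--M\'ezard conjecture also holds for $\rb$, then for every Serre weight $\sigma$ we have $Z_{\rb}(\sigma) \in \cZ$ and
$$\boxed{\loc Z_{\rb}(\sigma) = Z_H(J(\sigma)).}$$
\end{cor}

\begin{proof}
The first statement follows from Theorem \ref{thm:main} and Lemma \ref{lem:J}. Every Serre weight is the restriction of a simple module for $\mathrm{Res}_{k/\bbF_p}\GL_n$, and hence is an integral combination of Weyl modules. The classes $\sg(\lambda,\mathbf{1})$ therefore generate $K_0(\GL_n(\cO_F))$, and the second statement follows by linearity.
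\end{proof}

Together with Lemma \ref{lem:euler}, this proves part (2) of the theorem in the introduction.

\begin{rmk}
The conjecture is elementary for characters, since every nonzero special fibre is then the space of unramified twists. It is also known for two-dimensional representations of $G_{\bbQ_p}$ when $p \geq 5$, by \cite{Kis09,Pas,HT} and \cite[\S 8.3]{EG23}. Equation \eqref{eq:BMloc} is thus unconditional in the following situations:
\begin{itemize}
\item $\rb$ is a sum of characters;
\item $\rb$ is induced from a character and has prime dimension $\ell \neq p$;
\item $F = \bbQ_p$, $p \geq 5$, and every $\rb_i$ has dimension at most $2$.
\end{itemize}
\end{rmk}

Following Gee, Herzig and Savitt \cite{GHS}, let $W(\rb)$ be the set of Serre weights $\sigma$ with $Z_{\rb}(\sigma) \neq 0$.

\begin{cor}\label{cor:weights}
Assume all the hypotheses of Corollary \ref{cor:BM}, and let $\sigma$ be a Serre weight.
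\begin{enumerate}
\item In case (I), suppose each $Z_{\rb_i}$ takes Serre weights to effective cycles. Consider the set of $j$ for which $\theta \otimes \mathrm{H}^j(N(\cO_F),\sigma)$ has a constituent $\boxtimes_i \sigma_i$ with $\sigma_i \in W(\rb_i)$ for all $i$. If this set is nonempty and its elements all have the same parity, then $\sigma \in W(\rb)$.
\item In case (II), suppose $\rb'$ is a character. If the character of $\cO_{F'}^\times$ corresponding to $\rb'$ has multiplicity prime to $\ell$ in $J(\sigma)$, then $\sigma \in W(\rb)$.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), $Z_H(J(\sigma))$ is, up to sign, a nonempty sum of nonzero effective cycles. In (2), it is the stated multiplicity times a single component. In both cases $\loc Z_{\rb}(\sigma) \neq 0$.
\end{proof}

\subsection{An example}\label{sec:example}
Take $F = \bbQ_p$ with $p$ odd, $\rb = \chi_1 \oplus \chi_2$, and $\lambda = (a,0)$ with $0 \leq a \leq p-2$. Let $\omega$ be the mod $p$ cyclotomic character, and let $\fp$ be the locus of sums of unramified twists of $\chi_1$ and $\chi_2$. Then $J(\mathrm{Sym}^a) = z_1^{a+1} - z_2^{a+1}$, and \eqref{eq:BMloc} gives
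$$\loc Z\big(R_{\rb}^{\lambda,\mathbf{1}}/\varpi\big) = \begin{cases} [\fp] & \textnormal{if $(\chi_1,\chi_2)|_{I_F} = (\omega^{a+1},1)$ and $a < p-2$,} \\ -[\fp] & \textnormal{if $(\chi_1,\chi_2)|_{I_F} = (1,\omega^{a+1})$ and $a < p-2$,} \\ 0 & \textnormal{otherwise.} \end{cases}$$
If $a = p-2$ and $\rb$ is unramified, then $R_{\rb}^{\lambda,\mathbf{1}}$ is nonzero, but the contributions of the two families of split lifts cancel. So $\loc$ is not injective, and the parity condition in Corollary \ref{cor:weights} is not necessary for $\sigma$ to be a weight.

\end{document}
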